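\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem{dfn}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tP}{\widetilde{\Pi}}

\begin{document}

\title[The Poisson law in algebraic number fields]{The Riemann hypothesis and the Poisson law for primes in short intervals in algebraic number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

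\begin{abstract}
The number of primes in a random interval of size comparable to their mean spacing is expected to be Poisson distributed. Gallagher over the integers, and Tsai and Zaharescu over number fields, derived this from prime tuple conjectures. We show that in every number field of unit rank at least four it follows from the generalized Riemann hypothesis alone, when the center of the interval is a random point of bounded height.

For unit rank at least two we show, on the same hypothesis, that almost all short intervals contain the expected number of primes as soon as that number tends to infinity. The corresponding theorem of Selberg over the integers needs intervals which are longer by a factor $\log X$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation: the integers}
The following conjecture describes how primes should be distributed at the scale of their mean spacing.

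\begin{conj}[The Poisson law]\label{conj:poisson}
Fix $\lambda>0$ and choose $x$ uniformly from $[0,X]$. As $X\to\infty$, the number of primes in $(x,x+\lambda\log X]$ converges in distribution to a Poisson variable of mean $\lambda$.
\end{conj}

Gallagher \cite{Ga} deduced this from a uniform version of the Hardy--Littlewood conjectures. The recent refinements of Jha \cite{Jh} and Freiberg \cite{Fr} rest on hypotheses of the same kind. Without them much less is known. A positive proportion of these intervals contain exactly $m$ primes if $\lambda$ is small in terms of $m$ \cite{Ma}, and a positive proportion of prime gaps exceed any given multiple of the mean \cite{OA}.

The Riemann hypothesis is not known to give even the law of large numbers which goes with Conjecture \ref{conj:poisson}. On that hypothesis Selberg \cite{Se} showed that almost all intervals of length $\lambda\log X$ contain $\sim\lambda$ primes, provided $\lambda/\log X\to\infty$. To relax this to $\lambda\to\infty$ one assumes in addition a form of the pair correlation conjecture \cite{HB,GoMo}.

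\subsection{Background and motivation: algebraic number fields}
Let $K$ be a number field of degree $n$ and unit rank $r$, with ring of integers $\OO$. Gross and Smith \cite{GrSm} formulated Hardy--Littlewood conjectures for the prime elements of $\OO$, and from them Tsai and Zaharescu \cite{TsZa} derived the analogue of Conjecture \ref{conj:poisson}. Kuperberg, Rodgers and Roditty-Gershon \cite{KRR} used the same conjectures to predict the variance of prime counts in a ball of radius $Y^\delta$ placed at random in a ball of radius $Y$: it should be $1-\delta$ times the mean. The Poisson law includes the endpoint $\delta=0$ of this prediction.

We use the following set up.
\begin{itemize}
\item Let $K_\infty=\prod_v K_v\cong\mathbb{R}^n$, the product being over the $r+1$ infinite places. Volume is written $|\cdot|$ and is normalized so that $\OO$ has covolume $1$.
\item Let $|x|_v$ be the usual absolute value of the coordinate $x_v$. Put $\|x\|_v=|x|_v^{[K_v:\mathbb{R}]}$ and $Nx=\prod_v\|x\|_v$. The \emph{height} of $x$ is
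\[
\mathrm{ht}(x)=\prod_v\max(1,\|x\|_v).
\]
On $\OO$ this is the Weil height relative to $K$.
\item Let $\mathfrak{R}_K$ be the residue of $\zeta_K$ at $1$. By Mitsui's theorem \cite{Mi}, prime elements of norm about $X$ have density $H^{-n}$, where
\[
H=(\mathfrak{R}_K\log X)^{1/n}.
\]
\item Choose $x$ uniformly from $\{x\in K_\infty:\mathrm{ht}(x)\le X\}$, and define the point process
\[
\Pi_X=\{(\omega-x)/H:\ \omega\in\OO\text{ prime}\}.
\]
Thus $\Pi_X(\U)$ counts the primes in the short interval $x+H\U$.
\end{itemize}
By GRH we mean the Riemann hypothesis for all Hecke $L$-functions of $K$.

\subsection{Main results}

\begin{thm}\label{thm:poisson}
Let $r\ge4$ and assume GRH. As $X\to\infty$, $\Pi_X$ converges in distribution to the Poisson process of intensity $1$. In particular, if $\U$ is a convex body of volume $\lambda$, then
\[
\Prob\big(x+H\U\text{ contains exactly $m$ primes}\big)\longrightarrow e^{-\lambda}\frac{\lambda^m}{m!}\qquad(m\ge0),
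\]
and the counts in disjoint bodies are asymptotically independent. All moments of the counts converge as well, so the variance is asymptotic to the mean.
\end{thm}

The theorem applies to every field of degree at least $9$, and to every totally real field of degree at least $5$. Its arithmetic core is the next result, which needs fewer units.

\begin{thm}\label{thm:selberg}
Let $r\ge2$ and assume GRH. Let $\U$ be a convex body of volume $1$, and let $\lambda\to\infty$, however slowly, with $\lambda\le(\log X)^{O(1)}$. Then $x+\lambda^{1/n}H\U$ contains $(1+o(1))\lambda$ primes with probability $1-o(1)$.
\end{thm}

By Theorem \ref{thm:poisson}, the condition $\lambda\to\infty$ cannot be dropped. In \cite{KRR} the center $x$ is taken from a large ball for a norm on $\mathbb{R}^n$. In that setting we obtain the Poisson law after twisting the short interval by almost any unit.

\begin{cor}\label{cor:balls}
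Let $r\ge4$ and assume GRH. Fix a norm $\|\cdot\|$ on $K_\infty$ and a convex body $\U$. Put $X=Y^n$ and choose $x$ uniformly with $\|x\|\le Y$. For all but a proportion $o(1)$ of the units $u$ with $\max_v|u|_v\le Y$, the number of primes in $x+Hu\,\U$ is asymptotically Poisson with mean $|\U|$.
\end{cor}

These results are conditional and ineffective. They say nothing about a prescribed unit such as $u=1$, about the field $\mathbb{Q}$, or about the factor $1-\delta$ when $\delta>0$.

\subsection{Methods and their sources}
Multiplication by a unit preserves the primes and hardly changes the law of $x$. Intervals of many different shapes therefore have the same statistics, and an irregularity in one shape must occur in all of them.

Applied directly, GRH controls intervals whose volume is a large power of $\log X$. An irregularity at volume $(\log X)^{1+\delta}$ would have to come from frequencies which many units carry very close to zero. In Section \ref{sec:grh} we use the Subspace Theorem to show that such frequencies are too few to matter. Section \ref{sec:down} descends from there to the mean spacing. In Section \ref{sec:poisson} we show that any remaining dependence would allow a positive proportion of the primes to be located from a small sample, more precisely than the upper bound sieve permits.

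Several ideas are borrowed. Sieve majorants are used in the spirit of Green and Tao \cite{GT} and Conlon, Fox and Zhao \cite{CFZ}, and Lemma \ref{lem:matrix} is the trace method \cite{FK}. Lemma \ref{lem:sieve}(ii) is a uniform form of the singular series averages in \cite{Ga,TsZa}. The recurrence in Lemma \ref{lem:pisot} is found by the method of Thue and Pisot \cite{Pi}. Lemma \ref{lem:returns} and Proposition \ref{prop:poisson} are modelled on the positive entropy arguments of Rudolph \cite{Ru}, Host \cite{Ho}, and Einsiedler and Lindenstrauss \cite{EL}, although we do not use their theorems. Confining a set by means of a small sample of it is familiar from the container method \cite{BMS}.

\section{Some preliminary estimates}

Throughout, $L=\log X$ is large and implied constants may depend on $K$. We write $O^*$ when the implied constant is $1$. An element of $K_\infty$ is \emph{moderate} if its coordinates are at most $L^{O(1)}$. A \emph{box} is a set $C=\{\xi:\|\xi\|_v\le c_v\text{ for all }v\}$. Nonzero elements of a fractional ideal $\mathfrak a$ have norm at least $N\mathfrak a$, so cutting $C$ into small pieces gives
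\begin{equation}\label{eq:count}
\#\big(\mathfrak a\cap(y+C)\big)\ll1+|C|/N\mathfrak a,\qquad \#\big(\mathfrak a\cap C\setminus\{0\}\big)\ll|C|/N\mathfrak a .
\end{equation}

\subsection{A smooth choice of center}\label{sec:smooth}
Let $A=\{c\in K_\infty:Nc=1\}$. Fix smooth, nonnegative, compactly supported functions $\Psi_0$ on $(0,\infty)$ and $\Psi_1$ on $A$, such that the translates of the support of $\Psi_1$ by units are disjoint. Put $\Psi(y)=\Psi_0(Ny)\Psi_1(y/(Ny)^{1/n})$, normalized by $\int\Psi^2=1$, and put $\Psi_a(y)=\Psi(y/a)$.

Choose $a$ by Haar measure subject to $Na=X$ and $|a|_v\ge e^{\sqrt L}$ for all $v$. Then choose $x\in K_\infty$ with density $\Psi_a^2/X$, and choose $\alpha\in\OO$ with probabilities proportional to $\Psi_a(\alpha)^2$. \emph{Until the appendix, $\Pi_X$ is defined using this $x$.} The following properties will be used often, with changes of law measured in total variation.
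\begin{itemize}
\item[(T)] A moderate translation changes the law of $x$ by $O(e^{-\sqrt L/2})$.
\item[(U)] Multiplication by a moderate unit changes the law of $x$ by $O(L^{-1/2})$.
\end{itemize}
The first holds because $\Psi$ is smooth. The second holds because $(\log\|a\|_v)_v$ is uniform on a simplex of size $\asymp L$. Both are also true of $\alpha$, for integral translations.

Let $\Lambda(\beta)=\mathfrak{R}_K\log N\beta$ if $\beta$ is prime, and $\Lambda(\beta)=0$ otherwise. Up to a unit, $a/X^{1/n}$ lies in a fixed compact subset of $A$. So Mitsui's theorem gives $\E\Lambda(\alpha)\to1$ and $\E\,\Pi_X(\U)\to|\U|$.

\subsection{Sifted integers}
Let $\RR(z_0,z)$ be the set of elements of $\OO$ coprime to every rational prime in $(z_0,z]$. Its density is $\varrho(z_0,z)\asymp\log(2z_0)/\log z$.

\begin{lem}\label{lem:sieve}
Let $1\le s\le(\log L)^{1/5}$, $j\le2s$ and $z=X^{1/C_0s}$, where $C_0$ is a large constant. Fix any $a$ with $Na=X$, and draw $x$ from any coset of $\OO$ with weights $\Psi_a(x)^2$.

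\textup{(i)} If $h_1,\dots,h_j$ lie in the coset of $-x$ and occupy $\nu_\p$ classes modulo $\p$, then
\[
\Prob\big(x+h_i\in\RR(z_0,z)\text{ for all }i\big)=\big(1+O^*(e^{-2s})\big)\prod_{z_0<p\le z}\ \prod_{\p|p}\Big(1-\frac{\nu_\p}{N\p}\Big)+O\Big(\frac1X\Big).
\]

\textup{(ii)} Let $Q_1,\dots,Q_j$ be convex subsets of the ball of radius $L^3$, each containing a ball of radius $L^{1/3n}$. The expected number of $j$-tuples of distinct elements of $\RR(1,z)$ in $\prod_i(x+Q_i)$ is $(1+O^*(e^{-s}))\prod_i\varrho(1,z)|Q_i|$.
\end{lem}

\begin{proof}
We use the fundamental lemma \cite[Lem.~6.8]{FI}. For a sieve of dimension $\varkappa$ with constant $C$ and level $z^\varsigma$, where $\varsigma\ge9\varkappa+1$, it gives a relative error at most $e^{9\varkappa+1-\varsigma}C^{10}$.

(i) Remove a unit from $a$ and apply Poisson summation. This shows that $x$ is equidistributed modulo each integer $d\le X^{1/2n}$, with error $O(X^{-10})$. If all classes modulo some $p$ are removed, both sides vanish. Otherwise the proportion removed is at most $\min(nj/p,1-p^{-n})$. So the sieve has dimension $nj$ and constant $e^{O(j)}$, and the relative error is $e^{O(j)-C_0s/2n}$.

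(ii) Sum (i), with $z_0=1$, over distinct $h_i\in Q_i$, and split the product at $z_1=\exp((\log L)^{1/4})$. Each $h_i-h_{i'}$ has $O(\log L)$ prime factors. Hence the part with $p>z_1$ is $\varrho(z_1,z)^j(1+O(j^3\log L/z_1))$.

The part with $p\le z_1$ is the probability that every $\beta+h_i$ lies in $\RR(1,z_1)$, when $\beta$ is uniform over a period. For each $\beta$, the fundamental lemma with level $L^{1/10n^2}$ shows that $\beta+Q_i$ contains $\varrho(1,z_1)|Q_i|(1+O(1/z_1))$ elements of $\RR(1,z_1)$. These counts exceed $L^{1/4}$, so requiring the $h_i$ to be distinct has a negligible effect. All the new errors are $o(e^{-s})$.
\end{proof}

\subsection{Random matrices}
Let $J$ be the matrix with all entries $1$.

\begin{lem}\label{lem:matrix}
Let $Y,Y'$ be random $M\times M$ matrices. Let the entries of $Y'$ be independent, all Poisson or all Bernoulli, with mean $\varrho\ge1/M$. Suppose that each monomial of degree at most $2k$ in the entries of $Y$, averaged over permutations of the rows and columns, has expectation $1+O^*(\epsilon)$ times its expectation for $Y'$, where $\epsilon\le1$. Then the operator norm satisfies
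\[
\big(\E\|Y-\varrho J\|^2\big)^{1/2}\le4kM^{1/2k}(\varrho M)^{1/2}+2\epsilon^{1/2k}\varrho M .
\]
\end{lem}

\begin{proof}
Use the norm $[Z]=(\E\operatorname{tr}(ZZ^T)^k)^{1/2k}$, and expand $[Y'-\varrho J]^{2k}$ as a sum over closed walks. By independence, and in the Poisson case by the formula for moments in terms of cumulants, it is bounded by a sum over partitions of the $2k$ steps into $j$ blocks of size at least two. Each partition contributes $\varrho^j$ times the number of walks whose edge is constant on every block. There are at most $M^{j+1}$ such walks, and $j\le k$. Hence $[Y'-\varrho J]^{2k}\le(2k)^{2k}M(\varrho M)^k$.

Comparing monomials gives $[Y-\varrho J]^{2k}\le[Y'-\varrho J]^{2k}+\epsilon[Y'+\varrho J]^{2k}$. Finally $[Y'+\varrho J]\le[Y'-\varrho J]+2\varrho M$.
\end{proof}

\subsection{Rectangles and majorants}
For $j\in\Z$, divide $K_v$ into a grid of \emph{cells of level $j$} with a vertex at $0$. These are intervals of length $c4^j$ if $v$ is real, and squares of side $c2^j$ if $v$ is complex. A \emph{rectangle of type} $\bi\in\Z^{r+1}$ is a product of cells of levels $i_v$. Choose $c$ so that its volume is $4^{|\bi|}$, where $|\bi|=\sum_v i_v$. Write $\Z_0=\{\bi:|\bi|=0\}\cong\Z^r$ and $\one=(1,\dots,1)$, and let $\bi\vee\bi'$ be the coordinatewise maximum.

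\begin{dfn}
An $s$-majorant of a point process $\Pi$ is a point process $\Pi^+\supset\Pi$ with the following property. For some $1\le\kappa\ll s$, all $j\le2s$ and all rectangles $Q_i$, the expected number of $j$-tuples of distinct points of $\Pi^+$ in $\prod_iQ_i$ is $(1+O^*(e^{-s}))\prod_i\kappa|Q_i|$.
\end{dfn}

Let $b$ be uniform on a bounded fundamental domain for $A/\OO^\times$, independently of $x$, and put $\tP_X=b\,\Pi_X$. Units preserve the primes. So by (T) and (U), a map $y\mapsto cy+h$ with moderate $c\in A$ and moderate $h$ changes the law of $\tP_X$ by $O(L^{-1/2})$.

Call a rectangle \emph{admissible} if its sides exceed $L^{-1/2n}$ and it lies in the ball of radius $L^{1/2n}$. By Lemma \ref{lem:sieve}(ii), as far as admissible rectangles are concerned, $b(\RR(1,z)-x)/H$ is an $s$-majorant of $\tP_X$ for $s\le(\log L)^{1/5}$.

The next lemma says that an average of orthogonal functions remains small when it is sampled at the points of $\Pi$. The functions are allowed to depend on $\Pi$.

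\begin{lem}\label{lem:sampling}
Let $\Pi$ have an $s$-majorant, let $1\le k\le s$, and let $\W$ be a rectangle. Let $\mathcal I$ be a set of types of subrectangles of $\W$, with $|\bi|=t\ge0$ and $|\bi\vee\bi'|\le t+D$ for $\bi,\bi'\in\mathcal I$. Let $g_\bi$ be random real functions, pairwise orthogonal in $L^2(\W)$, such that $g_\bi$ is constant on rectangles of type $\bi$ and $\E\int_\W g_\bi^4\ll|\W|$. Then their average $F$ satisfies
\[
\frac1{|\W|}\E\sum_{y\in\Pi\cap\W}F(y)^2\ll\frac{s}{\#\mathcal I}+ks^{1/2}2^{D/k-t}+se^{-s/2k}.
\]
\end{lem}

\begin{proof}
Extend the sum to $\Pi^+$ and expand the square. A rectangle $Q$ of type $\bi\vee\bi'$ contains $M=|Q|/4^t\le4^D$ rectangles of each of the types $\bi$ and $\bi'$. They meet in $M^2$ rectangles of equal volume. The matrix $Y$ of counts of $\Pi^+$ in these satisfies Lemma \ref{lem:matrix}, with Poisson $Y'$, $\varrho M=\kappa4^t$ and $\epsilon=e^{-s}$. Moreover
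\[
\Big|\sum_{y\in\Pi^+\cap Q}g_\bi g_{\bi'}(y)-\kappa\int_Qg_\bi g_{\bi'}\Big|\le4^{-t}\|Y-\varrho J\|\,\|g_\bi\|_{L^2(Q)}\|g_{\bi'}\|_{L^2(Q)}.
\]
Take expectations, apply Cauchy--Schwarz and sum over $Q$. This gives the last two terms of the bound. The integrals add up to $\kappa\int_\W F^2$, which gives the first term by orthogonality.
\end{proof}

\section{Intervals of volume $(\log X)^{1+\delta}$}\label{sec:grh}

In this section and the next, $r\ge2$ and GRH holds. Put $f=\Lambda-1$. Fix an integral basis and $0<\delta<1$. Let $B$ be the set of $h\in\OO$ with coordinates in $[0,W)$, where $W=\lceil L^{(1+\delta)/n}\rceil$. For a unit $u$, let $P_uf(\alpha)$ be the mean of $f$ over $\alpha+uB$.

\begin{prop}\label{prop:delta}
We have $\E(P_1f(\alpha))^2\to0$.
\end{prop}

\subsection{The spectral measure}
Let $\OO^\vee$ be the inverse different. On the torus $K_\infty/\OO^\vee$ define
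\[
d\sigma(\theta)=\frac1X\,\E_a\Big|\sum_{\beta\in\OO}f(\beta)\Psi_a(\beta)e(\operatorname{Tr}\beta\theta)\Big|^2d\theta .
\]
If $T$ is an average of moderate integral translations, with multiplier $\widehat T$, then Parseval's identity and the smoothness of $\Psi$ give
\begin{equation}\label{eq:parseval}
\E(Tf(\alpha))^2=\int|\widehat T|^2d\sigma+o(1).
\end{equation}
Let $\q_\gamma$ be the annihilator of a torsion point $\gamma$. The following lemma is our only use of GRH.

\begin{lem}\label{lem:cell}
Let $C$ be a box with $c_v^{\pm1}\le L^{O(1)}$ and $Q=(\prod_vc_v)^{-1/2}\ge L$. For every $\theta$,
\[
\sigma(\theta+C)\ll\frac{L^4}Q+\sum_{\substack{0\ne\gamma\in\theta+2C\\N\q_\gamma\le Q}}\frac1{\phi(\q_\gamma)^2}.
\]
\end{lem}

\begin{proof}
By Minkowski's theorem there are a nonzero $q\in\OO$ and $\gamma\in q^{-1}\OO^\vee$ with $\|q\|_v\le Q^{1/(r+1)}$ and $\|q(\theta-\gamma)\|_v\ll c_vQ^{1/(r+1)}$ for all $v$. So $\theta+C\subset\gamma+C'$ for a box $C'$ with $|C'|\ll1/(Q\,Nq)$. The ideal $\q=\q_\gamma$ divides $q$.

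For $c\in(\OO/\q)^\times$, let $\Xi_c$ be the measure $\sum_{\beta\equiv c}\Lambda(\beta)\delta_\beta-dy/\phi(\q)$. Evaluating a Ramanujan sum, we find that the exponential sum at $\gamma+\xi$ is
\begin{equation}\label{eq:split}
\sum_ce(\operatorname{Tr}c\gamma)\,\widehat{\Psi_a\Xi_c}(\xi)+\frac{\mu(\q)}{\phi(\q)}\widehat{\Psi_a}(\xi)-\sum_{\beta\in\OO^\vee}\widehat{\Psi_a}(\gamma+\xi+\beta).
\end{equation}
The function $|\widehat{\Psi_a}|^2$ has mass $O(X)$, all but a negligible part of it within $e^{-\sqrt L/2}$ of the origin. If $\gamma\in\OO^\vee$, the last two terms cancel up to a negligible error. Otherwise $\gamma+2C'$ misses $\OO^\vee$ by \eqref{eq:count}, so the third term is negligible. The second then contributes $O(\phi(\q)^{-2})$, and is negligible unless $\gamma\in\theta+2C$.

For the first term of \eqref{eq:split} it suffices, by Cauchy--Schwarz, to show that
\[
\sum_c\int_{C'}|\widehat{\Psi_a\Xi_c}|^2\ll XL^4|C'|.
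\]
We argue by duality. Let $g_c$ have Fourier support in $C'$, with $\sum_c\|g_c\|_2^2=1$, and put $G(c,y)=\Psi_a(y)g_c(y)$. We must bound $|\int G\,d\Xi|^2$.

Both $G$ and $\Xi$ may be regarded as living on the group $\Gamma=((\OO/\q)^\times\times K_\infty^\times)/\OO^\times$, because the support of $G$ injects into it and $\Xi$ is invariant under units. Give $\Gamma$ the Haar measure induced by counting measure and $dy/Ny$. A character $\chi$ of $\Gamma$ has a frequency $t_v$ at each place, lying in $\mathbb{R}$ or $\mathbb{R}\times\Z$. The characters whose frequencies lie in a given unit cube have dual measure $O(1)$, uniformly in $\q$.

Let $\Psi_2$ be a smooth cutoff on $(0,\infty)$ equal to $1$ on the support of $\Psi_0$. Fourier inversion gives
\[
\int G\,d\Xi=\int\widehat G(\chi)S(\chi)\,d\chi,\qquad S(\chi)=\int_\Gamma\chi(c,y)\Psi_2(Ny/X)\,d\Xi .
\]
The sum over primes in $S(\chi)$ is an average over the Hecke characters extending $\chi$. The continuous part vanishes unless $\chi=N^{it}$, and in that case it cancels the polar term, by the class number formula. So GRH gives $S(\chi)\ll X^{1/2}\log^2(X+\sum_v|t_v|)$; see \cite[Thm.~5.15]{IK}.

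Let $T_v\ge1$ be $|a|_v$ times the radius of $C'$ at $v$, and put $\Omega(\chi)=\prod_v(1+|t_v|^2/T_v^2)^2$. By Bernstein's inequality each invariant derivative at $v$ costs a factor $O(T_v)$, so $\int|\widehat G|^2\Omega\ll1/X$. Also $\int|S|^2\Omega^{-1}\ll XL^4\cdot X|C'|$. Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Frequencies which return often}
Put $\tau=L^{1/10n}$. By the unit theorem there is a homomorphism $\bi\mapsto u_\bi$ from $\Z_0$ to $\OO^\times$, depending on $X$, with $\|u_\bi\|_v\asymp_\bi\tau^{i_v}$. Say that $\theta$ \emph{returns at} $\bi$ if $u_\bi\theta$ is within $\tau^{-9}$ of a point of $\OO^\vee$ at every place.

We need Evertse's consequence of the Subspace Theorem \cite[Thm.~2]{Ev}. If $x_1,\dots,x_m\in\OO$ have no vanishing nonempty subsum, then for each $v$ and $\epsilon>0$,
\begin{equation}\label{eq:evertse}
\Big\|\sum_ix_i\Big\|_v\gg_{m,\epsilon}\frac{\max_i\|x_i\|_v}{\prod_iNx_i}\,\big(\max_{i,w}|x_i|_w\big)^{-\epsilon}.
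\end{equation}

\begin{lem}\label{lem:pisot}
For each $l\ge1$ there is $m=m(l)$ with the following property. Fix a nonzero $\be\in\Z_0$ with $e_v=0$, and put $\vartheta=u_\be$. For large $X$ there is no $y\in K_v\subset K_\infty$ such that $1\le|y|_v\le\tau^l$ and
\[
\vartheta^jy=\beta_j+O(\tau^{-9}),\qquad\beta_j\in\OO^\vee,\qquad0\le j<2m.
\]
\end{lem}

\begin{proof}
Put $\ell=2l+2$ and $m=\ell+n\ell(\ell+1)$, and suppose $y$ exists. For $P=\sum P_iT^i\in\Z[T]$ of degree less than $m$, write $|P|=\max|P_i|$ and
\[
P[j]=\sum_iP_i\beta_{i+j}=\vartheta^jP(\vartheta)y+O(|P|\tau^{-9}),\qquad 0\le j\le m.
\]
Call $P$ a \emph{relation} if $|P|\le\tau$ and $P[0]=0$. A relation has $P(\vartheta)y\ll\tau^{-8}$. Since $|\vartheta|_v\asymp1$, each $P[j]$ is then a lattice point of size $O(\tau^{-8})$, and so vanishes.

For $|P|\le\tau$ the lattice point $P[0]$ is $O(\tau^{l+1})$ at $v$ and $O(1)$ elsewhere, so it takes $O(\tau^\ell)$ values. By the pigeonhole principle there are $\gg\tau^{m-\ell}$ relations. Let $g\in\Z[T]$ be their primitive greatest common divisor. It is a combination of relations with multipliers in $\mathbb{Q}[T]$ of degree less than $m$, so $g[0]=0$.

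Every relation is $gh$ with $h\in\Z[T]$ and $|h|\ll\tau/|g|$. Hence
\[
(\tau/|g|)^{m-\deg g}\gg\tau^{m-\ell}.
\]
It follows that $\deg g\le\ell$ and $|g|\ll\tau^{\ell/(m-\ell)}=\tau^{1/n(\ell+1)}$. Since $g[0]=0$ and $|y|_v\ge1$, we get $\|g(\vartheta)\|_v\ll\tau^{-8}$.

At some place $w$ we have $|\vartheta|_w\gg\tau^{1/2}$, which is much larger than $|g|$. So no subsum of the nonzero terms of $g(\vartheta)$ vanishes. Now \eqref{eq:evertse}, with $\epsilon$ small in terms of $\be$ and $l$, gives $\|g(\vartheta)\|_v\gg|g|^{-n(\ell+1)}\tau^{-1}\gg\tau^{-2}$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:returns}
Let $\eta>0$ and let $\A$ be a fixed, sufficiently large cube in $\Z_0$. The set of $\theta$ which return at $\eta\,\#\A$ or more points of $\A$ has $\sigma$-measure $o(1)$.
\end{lem}

\begin{proof}
Suppose not. Then there are arbitrarily large cubes $\A$ and sets $S\subset\A$ of density at least $\eta$ for which
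\[
\B=\{\theta:\theta\text{ returns at every point of }S\}
\]
satisfies $\sigma(\B)\gg1$ along a sequence of $X$. Fix such an $S$.

For $\bi\in\Z_0$ and $d\ge1$, call $(v,\bi,d)$ \emph{active} if some element of $\B-\B$ has a lift $\xi\in K_\infty$ with
\[
\tau^{-i_v-2}\le\|\xi\|_v\le\tau^{-i_v+1},\qquad\|\xi\|_w\le\tau^{-i_w-d}\quad(w\ne v).
\]
Pass to a subsequence of $X$ along which each triple is eventually active or eventually inactive. Order the places cyclically, and let $\mathbf f_v\in\Z_0$ have entry $1$ at $v$, entry $-1$ at the next place, and zeros elsewhere. We claim three properties.
\begin{itemize}
\item[(a)] If $(v,\bi,d)$ is active, $i'_v=i_v$ and $d'\le d-\|\bi-\bi'\|_\infty$, then $(v,\bi',d')$ is active.
\item[(b)] Suppose $(v,\bi',d)$ is active, $l=i_v-i'_v\ge3$, and $S$ contains $\bi+j\be$ for $0\le j<2m(l+2)$, where $\be\ne0$ and $e_v=0$. Then $d$ is bounded in terms of $\bi-\bi'$ and $\be$.
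\item[(c)] If $\bi\in S$ and $d\ge40n$, then at least one third of the triples $(v,\bi+l\mathbf f_v,d-1)$, with $v$ arbitrary and $d\le l<10d$, are active.
\end{itemize}
Property (a) is immediate. If $d$ were large in (b), the $v$-component of $u_\bi\xi$ would contradict Lemma \ref{lem:pisot}.

For (c), let $C_\bj$ be the box with $c_v=\tau^{-j_v}$. Let $\mathcal N(\bj)$ be the number of its translates needed to cover $\B$. Since $\B\subset O(1)\cdot C_{\bi+9\one}$, we have $\mathcal N(\bi+d\one)\ll\tau^{(r+1)d}$.

Now take $\bj=\bi+10d\one$ and $Q=\tau^{5(r+1)d}$. Cover $\B$ by translates of $C_\bj$ centered at a maximal separated subset of $\B$, so that their doubles have bounded overlap. Sum Lemma \ref{lem:cell} over this cover. The torsion points which occur lie in $O(1)\cdot C_{\bi+9\one}$, so by \eqref{eq:count} they contribute
\[
\ll\tau^{-9}\sum_{N\q\le Q}\frac{N\q}{\phi(\q)^2}\ll\tau^{-9}\log Q=o(1).
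\]
As $\sigma(\B)\gg1$, we conclude that $\mathcal N(\bi+10d\one)\gg Q/L^4=\tau^{5(r+1)d-40n}$.

Pass from $\bi+d\one$ to $\bi+10d\one$ in $9(r+1)d$ unit steps. The step which raises the $v$th entry from $i_v+l$ multiplies $\mathcal N$ by $O(\tau)$. If $(v,\bi+l\mathbf f_v,d-1)$ is inactive, it multiplies $\mathcal N$ only by $O(1)$. Indeed, two points of $\B$ in one translate of the current box then differ by some $\xi$ with $\|\xi\|_v<\tau^{-i_v-l-2}$. So at least $4(r+1)d-40n$ steps are active, which proves (c).

Regard $S$ and the set of active triples as a point in a compact space of configurations, on which $\Z_0$ acts by translation. Properties (a)--(c) define a closed invariant subset. Move the origin to a uniformly random point of $\A$, let $\A$ grow, and take a weak limit and then an ergodic component. We obtain an ergodic random configuration which satisfies (a)--(c) and has $\Prob(0\in S)>0$.

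By (c) and stationarity, $\max_v\Prob((v,0,d)\text{ active})\ge\frac13\Prob(0\in S)$ for all large $d$. These events decrease in $d$. So for some $v$ the set
\[
\mathcal J=\{i_v:\ (v,\bi,d)\text{ is active for all }d\}\subset\Z
\]
is nonempty with positive probability, and by ergodicity it is nonempty almost surely. Being stationary, it is almost surely unbounded below.

Since $r\ge2$, there is a nonzero $\be\in\Z_0$ with $e_v=0$. With positive probability $S\cap\Z\be$ has positive density, and then by Szemer\'edi's theorem it contains arbitrarily long progressions. Together with an element of $\mathcal J$ not exceeding $-3$, this contradicts (b).
\end{proof}

\subsection{A proof of Proposition \ref{prop:delta}}
Constants here may depend on $\delta$. Take $\eta$ and $\A$ as in Lemma \ref{lem:returns}. Let $u$ run over the $u_\bi$ with $\bi\in\A$. Put $G_u=P_u^*P_uf$, and let $F$ be the average of the $G_u$. All functions are evaluated at the random point $\alpha$.

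We have $G_u(u\alpha)=G_1(\alpha)$, and likewise for $P_uf$. So Lemma \ref{lem:sieve}(ii), applied with $a/u$, shows that $P_uf$ and $G_u$ have bounded fourth moments. Write $V=\E(P_1f)^2$. By (T) and (U), $\E fG_u=\E(P_uf)^2+o(1)=V+o(1)$. Averaging over $u$ and applying Cauchy--Schwarz,
\begin{equation}\label{eq:V}
V^2\ll\E\Lambda F^2+\E F^2+o(1).
\end{equation}

\medskip
\emph{Step 1:} We bound $\E F^2$. Let $\psi(\theta)\in[0,1]$ be the average of $|\widehat{P_1}(u\theta)|^2$. If $|\widehat{P_1}(u_\bi\theta)|^2>\eta$, then $u_\bi\theta\in\OO^\vee+O_\eta(1/W)$, so $\theta$ returns at $\bi$. By Lemma \ref{lem:returns}, $\psi\le2\eta$ outside a set of $\sigma$-measure $o(1)$. Therefore \eqref{eq:parseval} gives
\begin{equation}\label{eq:F2}
\E F^2=\int\psi^2d\sigma+o(1)\le2\eta\int\psi\,d\sigma+o(1)\ll\eta+o(1).
\end{equation}

\medskip
\emph{Step 2:} We introduce a majorant for $\Lambda$. Put $k=\lceil4/\delta\rceil$ and fix a large $s$. Let $\varrho=\varrho(e^s,z)\asymp s^2/L$, and let $\nu$ be $1/\varrho$ times the indicator of $\RR(e^s,z)$. Then $\Lambda(\alpha)\ll s^2\nu(\alpha)$.

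Define $B'$ like $B$, but with side $W'=\lceil L^{(1+\delta/2)/n}\rceil$, and put $M=\#B'$. Call $u=u_\bi$ and $u'=u_{\bi'}$ \emph{distant} if $\|\bi-\bi'\|_\infty>20n$. An equation $uh=u'h'$ with nonzero $h,h'\in B'-B'$ forces $\|u/u'\|_v^{\pm1}\ll W'^n\le L^2$ for all $v$. So for a distant pair the points $uh+u'h'$, with $h,h'\in B'$, are distinct.

For such a pair let $Y_{hh'}=\varrho\,\nu(\alpha+uh+u'h')$. By Lemma \ref{lem:sieve}(i), a product of $j\le2k$ distinct entries has expectation $\varrho^j\mathfrak S$, where
\[
1-O(e^{-s})\le\mathfrak S\le(1+O(e^{-s}))\prod_\Delta\ \prod_{\p|\Delta}\big(1+O(1/N\p)\big).
\]
Here $\Delta$ runs over the differences of the $j$ points, and $\p$ over primes lying above some $p>e^s$.

By the inequality of arithmetic and geometric means, the double product is at most the mean over $\Delta$ of $\sum_{\mathfrak d|\Delta}C^{\omega(\mathfrak d)}/N\mathfrak d$. In this sum $\mathfrak d$ is a product of $\omega(\mathfrak d)$ distinct primes of the same kind, and $N\mathfrak d\le L^{O(1)}$. When rows and columns are permuted at random, \eqref{eq:count} gives $\Prob(\mathfrak d|\Delta)\ll1/N\mathfrak d+1/M$. So $\mathfrak S$ has mean $1+O(e^{-s})$ for large $X$.

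We may now apply Lemma \ref{lem:matrix} with Bernoulli $Y'$. Since $\varrho M\gg L^{\delta/2}$ and $M^{1/k}\ll L^{3\delta/8}$, we obtain
\begin{equation}\label{eq:Y}
\big(\E\|Y-\varrho J\|^2\big)^{1/2}\ll\big(e^{-s/2k}+o(1)\big)\varrho M .
\end{equation}
The same computation with $j\le2$ shows that the mean of $\nu$ over $\alpha+uB'$ has second moment $O(1)$.

\medskip
\emph{Step 3:} We compare $\E\nu F^2$ with $\E F^2$. For $h\in B'$ we have
\[
G_u(\alpha-uh)-G_u(\alpha)\ll(W'/W)\,G_u^+(\alpha),
\]
where $G_u^+(\alpha)$ is the mean of $|f(\alpha+uh_1)|$ over $h_1$ with coordinates in $[-2W,2W]$. Lemma \ref{lem:sieve}(i), for at most three points, gives $\E(1+\nu)G_u^+G_{u'}^+\le L^{o(1)}$. (Each coincidence among the points costs a factor $L$ and has frequency $O(W^{-n})$.) Using (T), we find that uniformly for $h,h'\in B'$,
\[
\E\,\nu G_uG_{u'}=\E\,\nu(\alpha+uh+u'h')\,G_u(\alpha+u'h')\,G_{u'}(\alpha+uh)+o(1).
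\]
The same holds with $1$ in place of $\nu$.

Subtract the two identities and average over $h,h'$. The right side becomes a bilinear form in $Y-\varrho J$. For distant pairs, \eqref{eq:Y} and the fourth moment bounds therefore give $\E(\nu-1)G_uG_{u'}\ll e^{-s/2k}+o(1)$.

Shifting by $uh$ alone, and using the last sentence of Step 2, gives $\E\nu G_u^2\ll1$. So the pairs which are not distant contribute $O(1/\#\A)$ to $\E(\nu-1)F^2$. Combining this with \eqref{eq:V} and \eqref{eq:F2},
\[
\limsup_{X\to\infty}V^2\ll s^2\big(\eta+1/\#\A+e^{-s/2k}\big).
\]
Take $s$ large, then $\eta$ small, and then $\A$ large. \qed

\section{Down to the mean spacing: a proof of Theorem \ref{thm:selberg}}\label{sec:down}

Let $V(t)=\E(\tP_X(Q)/|Q|)^2$, where $Q$ is a cube of volume $4^t$ at the origin. Put $T=\lfloor c\log L\rfloor$, with $c$ so small that all rectangles below are admissible. For $0\le t\le4T$, Lemma \ref{lem:sieve}(ii) bounds the fourth moments of these normalized counts. By the approximate invariance of $\tP_X$, replacing $Q$ by any admissible rectangle of the same volume changes $V(t)$ by $O(L^{-1/4})$.

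\medskip
\emph{Step 1:} We bound second differences of $V$. Let $1\le t\le T$, $t'\in\{t,2t\}$ and $k=\lfloor\min(t^{1/10},T/t)\rfloor$. Let $\W$ be a rectangle of type $2T\one$ with a vertex at $0$. Let $Z_\bi(y)=\tP_X(Q)/|Q|$, where $Q$ is the rectangle of type $\bi$ containing $y$. For the $k^2$ types
\[
\bi=(j_1t,\ 2j_2t,\ t-j_1t-2j_2t,\ 0,\dots,0),\qquad0\le j_1,j_2<k,
\]
define
\[
g_\bi=Z_\bi-Z_{\bi+(t,0,0,\dots)}-Z_{\bi+(0,t',0,\dots)}+Z_{\bi+(t,t',0,\dots)}.
\]
Any two of these are martingale differences over disjoint ranges of levels, at the first place or at the second. So they are orthogonal.

The mean of $Z_\bi^2$ over $\W$ equals $|\W|^{-1}\sum_{y\in\tP_X\cap\W}Z_\bi(y)$. Hence the average $F$ of the $g_\bi$ satisfies
\[
\frac1{|\W|}\E\sum_{y\in\tP_X\cap\W}F(y)=V(t)-V(2t)-V(t+t')+V(2t+t')+O(L^{-1/4}).
\]
Apply Lemma \ref{lem:sampling} with $D=3kt$, $s=\lceil12k^{3/2}\rceil$, and $6k$ in place of $k$. Its bound is $O(k^{-1/2})$. By Cauchy--Schwarz, the left side above is $O(k^{-1/4})$.

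\medskip
\emph{Step 2:} We sum these bounds. Put $\Delta(t)=V(t)-V(2t)$. Adding the two cases of $t'$ gives
\[
\Delta(t)=\tfrac12\Delta(2t)+O\big(t^{-1/40}+(t/T)^{1/4}\big).
\]
Iterate until the argument exceeds $T$, where $\Delta\ll1$. This yields $\Delta(t)\ll t^{-1/40}+(t/T)^{1/4}$. Fix $t$ and $0<\epsilon<1$, and choose $t_1=2^jt\in(\epsilon T/2,\epsilon T]$. Then
\[
V(t)=V(t_1)+O(t^{-1/40}+\epsilon^{1/4}).
\]

\medskip
\emph{Step 3:} We apply Proposition \ref{prop:delta}. Choose a fixed $\delta>0$ with $4^{t_1}\ge L^{2\delta}$, and let $Q$ be the cube of volume $4^{t_1}$. The set $Hb^{-1}Q$ has bounded eccentricity, and its sides are $\gg L^{\delta/n}W$. By (T) we may round $x$ to a lattice point distributed essentially as $\alpha$. Then $\tP_X(Q)/|Q|-1$ is an average of values $P_1f(\alpha+h)$, up to an error whose absolute value has mean $o(1)$. Proposition \ref{prop:delta} and the fourth moment bound show that $V(t_1)\to1$.

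Let $\epsilon\to0$, and recall that the mean count is asymptotic to the volume. For every fixed rectangle $Q$ of volume $4^t$, $t\ge1$, we obtain
\begin{equation}\label{eq:lln}
\limsup_{X\to\infty}\ \E\Big(\frac{\tP_X(Q)}{|Q|}-1\Big)^2\ll t^{-1/40}.
\end{equation}
By (T), this holds uniformly for moderate translates of $Q$.

The count in Theorem \ref{thm:selberg} is $\tP_X(\lambda^{1/n}b\,\U)$, and this region lies in a deterministic ball of volume $O(\lambda)$. Tile the ball by translates $Q'$ of $Q$. The count differs from $\lambda$ by at most $\sum_{Q'}|\tP_X(Q')-|Q'||+o(\lambda)$. This has mean $O(t^{-1/80}\lambda)$ for large $X$, and $t$ is arbitrary. Theorem \ref{thm:selberg} follows for the smooth choice of $x$, and the appendix transfers it to the height. \qed

\section{Independence: a proof of Theorem \ref{thm:poisson}}\label{sec:poisson}

\begin{prop}\label{prop:poisson}
Let $r\ge4$. Let $\Pi$ be a point process on $K_\infty$ of intensity $1$, whose law is invariant under translations and under $A$. Suppose that $\Pi$ has an $s$-majorant for every $s$, and that $\Pi(Q)/|Q|\to1$ in $L^2$ as the volume of the rectangle $Q$ tends to infinity. Then $\Pi$ is a Poisson process.
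\end{prop}

\begin{proof}[Deduction of Theorem \ref{thm:poisson}]
The processes $\Pi_X$, $\tP_X$ and each of the majorants have bounded intensity, so they are tight. Take a joint subsequential limit, and call the first two limits $\Pi$ and $b\Pi$. The limit of the $(s+1)$-majorants is an $s$-majorant, the spare moments giving uniform integrability. Together with \eqref{eq:lln}, this shows that $b\Pi$ satisfies the hypotheses of Proposition \ref{prop:poisson}.

So the Poisson law is the average over $b$ of the stationary laws of $b\Pi$. Since it is ergodic under translations, $b\Pi$ is Poisson for almost every fixed $b$. Hence $\Pi$ is Poisson. The appendix transfers this to the height and supplies the moments.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poisson}]
The majorants show that $\Pi$ has correlation functions satisfying
\begin{equation}\label{eq:rho}
\rho_j\le(Cj)^j\qquad(j\ge1).
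\end{equation}
We must show that all of them equal $1$. By stationarity we may work in the positive orthant, where every bounded set lies in a rectangle.

A \emph{Haar function} of type $\mathbf q$ is a function supported on a rectangle of type $\mathbf q$, constant on rectangles of type $\mathbf q-\one$, and of mean zero in each variable $y_v$ separately. We claim that
\begin{equation}\label{eq:haar}
\int\rho_{m+1}(y,y_1,\dots,y_m)\,h(y)\,\varphi(y_1,\dots,y_m)=0
\end{equation}
for all $m\ge1$, all Haar functions $h$, and all bounded $\varphi$ of bounded support.

Assume this for the moment. Take a rectangle $Q$. For a set $S$ of places, let $Q_S$ be obtained by enlarging the cells of $Q$ at the places in $S$ to a high level $T$. The function $\sum_S(-1)^{\#S}\mathbf 1_{Q_S}/|Q_S|$ is a finite sum of Haar functions. So the mean over $Q$ of $y\mapsto\int\rho_{m+1}(y,\cdot)\varphi$ is an alternating sum of its means over the $Q_S$ with $S\ne\emptyset$.

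Each of these means tends to $\int\rho_m\varphi$ as $T\to\infty$, because $\Pi(Q_S)/|Q_S|\to1$ in $L^2$. Hence $\rho_{m+1}(y,\cdot)=\rho_m$, and by induction every $\rho_m$ is $1$. These moments determine the Poisson process.

Suppose now that \eqref{eq:haar} fails for some real $h$ of type $\mathbf q$ and some real $\varphi$. We reach a contradiction in four steps.

\medskip
\emph{Step 1:} We construct statistics which recognize points of $\Pi$. Let $h$ and $\varphi$ be supported in $Q^*$ and $(Q^*)^m$, where $Q^*$ is a rectangle of type $\mathbf q^*$. For $\bi\in\Z_0$, let $Q_\bi(y)$ be the rectangle of type $\mathbf q^*+\bi$ containing $y$. Let $\iota$ be the positive diagonal affine map taking it onto $Q^*$. For a locally finite set $\xi$ define
\[
\Phi_\bi(y;\xi)=h(\iota y)\sum_{\substack{y_1,\dots,y_m\in\xi\cap Q_\bi(y)\\\text{distinct}}}\varphi(\iota y_1,\dots,\iota y_m).
\]
As a function of $y$, this is a sum of Haar functions of type $\mathbf q+\bi$.

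For a large rectangle $\W$, write $\E^\circ$ and $\Prob^\circ$ for the probability measure $|\W|^{-1}\E\sum_{y\in\Pi\cap\W}$. Under it, the joint law of finitely many of the variables $\Phi_\bi(y;\Pi\setminus\{y\})$ does not depend on $\W$, once $\W$ is large enough. By the invariance of $\Pi$, these variables form a stationary field on $\Z_0$. The field has finite moments, and its mean is nonzero because \eqref{eq:haar} fails.

By the mean ergodic theorem, its averages over growing boxes in $\Z_0$ converge in $L^2$, uniformly under translation of the box. The limit $\Phi_\infty$ has nonzero mean. Fix $\eta>0$ with $\Prob^\circ(|\Phi_\infty|>3\eta)>3\eta$.

Let $\Pi'$ be a sample which retains each point of $\Pi$ independently with probability $\epsilon$. Here $\epsilon$ is fixed and small compared with $\eta^3$. Given $\Pi$ and $y$, the variable $\epsilon^{-m}\Phi_\bi(y;\Pi'\setminus\{y\})$ has mean $\Phi_\bi(y;\Pi\setminus\{y\})$.

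Two such variables are conditionally independent unless $Q_\bi(y)\cap Q_{\bi'}(y)$ contains another point of $\Pi$. Since $\rho_2$ is bounded, the probability of this tends to $0$ as $\bi-\bi'\to\infty$. Fourth moments are bounded, so the averages of the sampled variables also converge to $\Phi_\infty$.

\medskip
\emph{Step 2:} We use these statistics to define a small set. Let $D$ be a large integer and $\ell=\lceil7\log_4D\rceil$. Take $\W$ of volume $R=4^{D^2}$. The \emph{depth} of a subrectangle is the type of $\W$ minus its own type.

We form partitions $\mathcal P_0,\dots,\mathcal P_I$ of $\W$ into rectangles. The first has depth $\lceil D^2/(r+1)\rceil+10r^2D$ at every place. Each later one increases the depth at one place by $\ell$. We continue for as long as the depths can be kept at most $D^2-10r^2D$. Thus
\[
I=(r+o(1))D^2/\ell .
\]

Suppose step $i$ starts from depth $\mathbf d$ and refines the place $v$. We index the $\Phi_\bi$ by the depth $\be$ of the type $\mathbf q+\bi$, so that $|\be|=D^2-|\mathbf q|$. Since $|\mathbf d|\ge D^2+10r^2D$ and $d_v+\ell\le D^2-10r^2D$, there is such a depth $\be^0$ with
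\[
e^0_v=d_v+\ell-1,\qquad2rD\le e^0_w\le d_w-2rD\quad(w\ne v).
\]
Let $v'$ be the place following $v$. Let $F_i(y;\xi)$ be the average of $\epsilon^{-m}\Phi_\be(y;\xi)$ over the box
\[
-\sqrt\ell<e_v-e_v^0\le0,\qquad0\le e_w-e_w^0<D\quad(w\ne v,v').
\]
On $\W$ this function depends only on $\xi\cap\W$, and it is constant on the rectangles of $\mathcal P_i$. Let $U_i(y;\xi)$ be the mean of $F_i^2$ over the rectangle of $\mathcal P_{i-1}$ containing $y$. Put
\[
E_i(\xi)=\{y\in\W:\ |F_i(y;\xi)|>\eta,\ \ U_i(y;\xi)\le\eta^2D^{-1.9}\}.
\]
Let $G(\xi)$ be the set of points lying in at least $0.99I$ of the sets $E_i(\xi)$.

Each $E_i(\xi)$ is a union of rectangles of $\mathcal P_i$. By Chebyshev's inequality it occupies at most a proportion $D^{-1.9}$ of each rectangle of $\mathcal P_{i-1}$. So for every $\xi$,
\begin{equation}\label{eq:G}
|G(\xi)|\le R\,2^ID^{-1.881I}=R^{1-1.881r/7+o(1)}\le R^{-1/20},
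\end{equation}
since $r\ge4$.

\medskip
\emph{Step 3:} We show that $G(\Pi')$ contains many points of $\Pi$. The main estimate is
\begin{equation}\label{eq:U}
\E^\circ U_i(y;\Pi')\le D^{-2+o(1)},
\end{equation}
uniformly in $i$. By convexity it is enough to prove this with $F_i$ replaced by the average over the $D^{r-1}$ depths which have a given value of $e_v$.

On a rectangle of $\mathcal P_{i-1}$, the functions $\Phi_\be$ depend only on $y_v$. Let $y^\zeta$ be obtained from $y$ by moving $y_v$ to the relative position $\zeta$ within its cell of depth $d_v$. Then $U_i(y)$ is the mean over $\zeta$ of $F_i(y^\zeta)^2$.

Fix $\zeta$ and put $g_\be(y)=\epsilon^{-m}\Phi_\be(y^\zeta;\Pi')$. These functions have bounded fourth moments. They are orthogonal, because any two of the depths differ at a place other than $v$. Moreover $g_\be$ is constant on rectangles of depth $d_v$ at $v$ and $e_w+1$ at each $w\ne v$. Such rectangles have volume $4^t$ with $t=\ell+O(\sqrt\ell)$, so $2^t=D^{7/2+o(1)}$.

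The depths differ from one another by $O(D)$. So Lemma \ref{lem:sampling}, with $k=D$ and $s=\lceil D\log^2D\rceil$, gives
\[
\E^\circ F_i(y^\zeta)^2\ll sD^{1-r}+Ds^{1/2}2^{-t}+se^{-(\log D)^2/2}\le D^{-2+o(1)}.
\]
This proves \eqref{eq:U}.

By Step 1 and \eqref{eq:U}, the probability that $|\Phi_\infty|>3\eta$, $y\notin\Pi'$ and $y\notin E_i(\Pi')$ is $o(1)$, uniformly in $i$. Markov's inequality then gives
\[
\Prob^\circ\big(y\in G(\Pi')\setminus\Pi'\big)\ge3\eta-\epsilon-o(1)\ge2\eta .
\]

\medskip
\emph{Step 4:} We show that this is incompatible with \eqref{eq:rho}. Put $l=\lceil\eta R\rceil$. Since $\E\,\Pi(\W)^2\ll R^2$, with probability $\gg\eta^2$ the set $G(\Pi')$ contains at least $l$ points of $\Pi\setminus\Pi'$. Also $\Pi'(\W)\le l/100$ outside an event of probability at most $100\epsilon/\eta$.

So with probability bounded below independently of $D$, the set $\Pi\cap\W$ has disjoint subsets $\xi,\xi'$ with
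\[
\#\xi\le l/100,\qquad\#\xi'=l,\qquad\xi'\subset G(\xi).
\]
But by \eqref{eq:rho} and \eqref{eq:G}, the expected number of such pairs is at most
\[
\sum_{j\le l/100}(2Cl)^{j+l}\,\frac{R^j}{j!}\,\frac{R^{-l/20}}{l!}\le e^{O(R)}R^{l/100-l/20}.
\]
This tends to $0$ as $D\to\infty$. The contradiction proves \eqref{eq:haar}.
\end{proof}

\appendix
\section{Different ways to choose a short interval}

\subsection*{From the smooth choice to the height}
The region $\mathrm{ht}(x)\le X$ has volume $\asymp XL^r$. Under both the uniform law on this region and the law of Section \ref{sec:smooth}, with probability $1-o(1)$ we have $|x|_v\ge e^{2\sqrt L}$ for all $v$. On that set $\mathrm{ht}(x)=Nx$, and the two densities are proportional to $\mathbf 1_{(0,1]}(Nx/X)$ and $\Psi_0(Nx/X)^2$. The measure of the part with $Nx/X$ in a fixed interval is asymptotically proportional to the length of the interval.

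Choose $\Psi_0^2$ close to $\mathbf 1_{(0,1]}$ in $L^1$. Then the two laws are as close as we please in total variation for large $X$. This transfers Theorem \ref{thm:selberg}, and the convergence in distribution in Theorem \ref{thm:poisson}.

For the moments it suffices to show that each one is bounded. The region is covered by $O(L^r)$ boxes $aC$, with $C$ fixed and $Na=X$. The proof of Lemma \ref{lem:sieve} applies to any smooth compactly supported weight, in particular to one which is positive on $C$. So it bounds the moments of the number of elements of $\RR(1,z)$ in $x+H\U$, for $x$ in each such box. Only $X^{1/2+o(1)}$ primes outside $\RR(1,z)$ can occur. Each occurs for a set of $x$ of volume $O(L)$, on which the count is $O(L)$, so their effect is negligible.

\subsection*{A proof of Corollary \ref{cor:balls}}
The interval $x+Hu\,\U$ contains as many primes as $x'+H\U$, where $x'=x/u$. Choose $u$ uniformly from the $\asymp L^r$ units in question. Then $\mathrm{ht}(x')\le CX$, and $x'$ has density
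\[
\ll\frac{(1+|\log(Nx'/X)|)^r}{XL^r}.
\]
Relative to the uniform law on $\mathrm{ht}\le CX$, this density is bounded in $L^2$. So events of small probability for that law also have small probability for $x'$.

Fix $m$ and a large cube. Consider the proportion of $y$ in the cube for which $x'+H(y+\U)$ contains exactly $m$ primes. By Theorem \ref{thm:poisson} and the ergodic theorem for the Poisson process, this proportion is close to $e^{-|\U|}|\U|^m/m!$ with probability close to $1$. By Markov's inequality the same is true conditionally on $u$, for most $u$.

Finally, all but a proportion $o(1)$ of the units satisfy $\max_v|u|_v\le Y/L^2$. For these, translation by $Hy$ changes the conditional law of $x'$ by $o(1)$, so the average over $y$ may be removed. Letting the cube grow slowly proves the corollary. \qed

\end{document}
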